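\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,latexsym}

\title{Stability of the Borell-Brascamp-Lieb inequality\\ at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\proofbox}{\mbox{ $\Box$}\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{{\rm co}\,}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theo}[lemma]{THEOREM}
\newtheorem{example}[lemma]{Example}
\newtheorem{coro}[lemma]{COROLLARY}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{remark}[lemma]{REMARK}

\begin{document}
\maketitle

\begin{abstract}
We obtain a stability estimate of optimal order for the Borell-Brascamp-Lieb
inequality at the critical exponent $-1/n$, with no concavity assumption.
The method also yields stability of the Sobolev inequality for every norm.
\end{abstract}

\section{The problem}

The Pr\'ekopa-Leindler inequality is the case $p=0$ of a family of inequalities
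due to C. Borell \cite{Bor75} and H.J. Brascamp, E.H. Lieb \cite{BrL76}.
Given $\lambda\in(0,1)$, let $M_p(u,v)=((1-\lambda)u^p+\lambda v^p)^{1/p}$ for
$u,v>0$, with the usual meaning for $p=0$, and let $M_p(u,v)=0$ if $uv=0$.

\begin{theo}[Borell, Brascamp-Lieb]
Let $p\geq-\frac1n$. If $f,g,m$ are non-negative Borel functions on $\R^n$ with
\begin{equation}
\label{BBL}
\int f=\int g=1,\qquad m((1-\lambda)x+\lambda y)\geq M_p(f(x),g(y))
\mbox{ \ for all $x,y$},
\end{equation}
then $\int m\geq 1$.
\end{theo}

As $M_p$ increases with $p$, the critical case $p=-\frac1n$ implies all the
others. We call $h\geq 0$ $p$-concave if
$h((1-\lambda)x+\lambda y)\geq M_p(h(x),h(y))$ for all $x,y,\lambda$.
According to S. Dubuc \cite{Dub77}, equality for $p>-\frac1n$ forces $f,g,m$ to
be translates of one $p$-concave function. For $p=-\frac1n$, the dilations
$f(x)\mapsto a^nf(ax)$ have to be allowed as well.

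K.M. Ball and K.J. B\"or\"oczky \cite{BB10} proved stability for $n=1$, $p=0$
and log-concave $m$. They asked about the optimal order, about higher
dimensions, and whether the concavity of $m$ is needed. After the partial
results in \cite{BB11,BD21,BFR24,FR24,GS17,RS17}, these questions were settled
for all $p>-\frac1n$ by A. Figalli, P. van Hintum, M. Tiba \cite{FHT3}: if
$\int m\leq1+\varepsilon$, then $f$ and $g$ are within
$c(n,\lambda,p)\sqrt\varepsilon$ in $L_1$ of translates of a $p$-concave
function. A simpler proof for $p=0$ is due to J.M. Machado, J.P.G. Ramos
\cite{MR26}. The constant necessarily blows up as $p\to-\frac1n$, and the
critical case is excluded in \cite{FHT3}. That case is our subject.

\begin{theo}
\label{main}
For $n\geq1$ and $\tau\in(0,\frac12]$ there exists $c=c(n,\tau)$ as follows.
Let $f,g,m$ satisfy (\ref{BBL}) with $p=-\frac1n$ and
$\lambda\in[\tau,1-\tau]$, and let
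\begin{equation}
\label{sup}
\tau\sup f\leq\sup g\leq\tau^{-1}\sup f,
\end{equation}
where both suprema may be infinite. If $\int m\leq1+\varepsilon$ for
$\varepsilon\in(0,1]$, then there exist $a,a'\in[c^{-1},c]$ and $b,b'\in\R^n$
such that
\begin{eqnarray*}
\int_{\R^n}|f(x)-a^n g(ax+b)|\,dx&\leq&c\sqrt\varepsilon,\\
\int_{\R^n}|f(x)-(a')^n m(a'x+b')|\,dx&\leq&c\sqrt\varepsilon.
\end{eqnarray*}
\end{theo}

The order $\sqrt\varepsilon$ is optimal (Example~\ref{exsharp}). At the critical
exponent, dilating $g$ has the same effect as changing $\lambda$. Condition
(\ref{sup}) is thus the counterpart of $\lambda\in[\tau,1-\tau]$, and it cannot
be omitted (Example~\ref{exsup}).

If one of $f,g,m$ is $(-\frac1n)$-concave, then Theorem~\ref{main} places all
three within $O(\sqrt\varepsilon)$ of dilated and translated copies of it.
Without such an assumption, the critical case differs from all the others:
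{\it the deficit $\varepsilon$ may tend to zero while $f=g$ stays away from
every $(-\frac1n)$-concave function} (Example~\ref{exfail}). The only
obstruction is the spreading of mass over many scales.

\begin{theo}
\label{concave}
In Theorem~\ref{main}, assume in addition that
$(\sup f)^\beta\int f^{1-\beta}\leq\Gamma$ for some $\beta\in(0,1)$ and
$\Gamma<\infty$. Then for any $\alpha\in(0,1)$, there is a $(-\frac1n)$-concave
$h$ with $\int|f-h|\leq c(n,\tau,\alpha,\beta,\Gamma)\,\varepsilon^\alpha$.
\end{theo}

The critical case also determines the rate of the blow-up mentioned above.

\begin{coro}
\label{rate}
Let $f,g,m$ satisfy (\ref{BBL}) with $p>-\frac1n$ and
$\lambda\in[\tau,1-\tau]$, and let $\int m\leq1+\varepsilon$, $\varepsilon>0$.
Then for some $b\in\R^n$,
$$
\int_{\R^n}|f(x)-g(x+b)|\,dx\leq c(n,\tau)\sqrt{\frac{\varepsilon}{\min\{1,1+np\}}}.
$$
\end{coro}

An example in \cite{FHT3} shows that $(1+np)^{-1/2}$ cannot be improved. The
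upper bound there is $(1+np)^{-1}$; it requires one function to be $p$-concave,
but it has the optimal dependence on $\lambda$, which we do not track.

S.G. Bobkov, M. Ledoux \cite{BL08} deduced the sharp Sobolev inequality from a
relative of (\ref{BBL}); see also \cite{BCFGG}. Our method applies to it, too.
Let $1<p<n$, $p'=\frac p{p-1}$ and $p^*=\frac{np}{n-p}$. Let $|\cdot|_K$ be any
norm on $\R^n$, with unit ball $K$ and dual norm $h_K$. The minimum $S_K$ of
$\int h_K(\nabla\varphi)^p$ under $\int|\varphi|^{p^*}=1$ is attained when
$|\varphi|^{p^*}$ lies in the family ${\cal M}_K$ of probability densities
$(a+b|x-x_0|_K^{p'})^{-n}$, $a,b>0$ (see \cite{CNV04}).

\begin{theo}
\label{sobolev}
If $\int|\varphi|^{p^*}=1$ and
$\int h_K(\nabla\varphi)^p\leq(1+\varepsilon)S_K$, then
$$
\inf_{g\in{\cal M}_K}\int_{\R^n}\left||\varphi|^{p^*}-g\right|\leq
c(n,p)\sqrt\varepsilon .
$$
\end{theo}

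No smoothness or strict convexity of $K$ is assumed. For the Euclidean norm,
stability is due to G. Bianchi, H. Egnell \cite{BE91} if $p=2$, and to
\cite{CFMP} in general, with the sharp estimate for the gradients in
\cite{FZ22}. For general norms and $p=1$, it is due to \cite{FMP13}. We do not
know of an earlier estimate of this order for general norms and $p>1$.

\begin{remark}
We do not obtain good dependence of the constants on $n$ and $\tau$, the
exponent $\alpha=1$ in Theorem~\ref{concave}, or an estimate for the gradients
in Theorem~\ref{sobolev}.
\end{remark}

Here is the plan. The critical inequality is a Brunn-Minkowski inequality for
epigraphs in the upper half-space, measured by hyperbolic volume
(Section~\ref{secupper}). We match the heights in two epigraphs by a
transportation map, and apply the stability of the ordinary Brunn-Minkowski
inequality in $\R^{n+1}$ to their truncations (Section~\ref{sectrans}). This
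gives one homothety for each dyadic scale, and Section~\ref{secglue} replaces
them by a single one. The transportation map may degenerate once the mass per
scale drops below $\sqrt\varepsilon$, although most of the mass may lie beyond
that point. There we show that the epigraphs almost coincide and are almost
invariant under dilations (Section~\ref{secmain}).

Transporting heights is a classical idea, used for stability in
\cite{BB11,BD21,FHT3,MR26}. Passing to sets of higher dimension was used for
$p>0$ in \cite{GS17,RS17}, and translations belonging to consecutive dyadic
truncations are compared in \cite{FHT3}.

\section{Some elementary properties of upper sets}
\label{secupper}

We write $x\ll y$ or $x=O(y)$ if $|x|\leq cy$, where $c$ depends only on $n$ and
$\tau$ unless stated otherwise, and $x\approx y$ if $x\ll y\ll x$. Lebesgue
measure is $|\cdot|$, and $\co X$ is the closed convex hull of $X$.

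Let $N=n+1$. We call $s$ the height of $(x,s)\in\R^n\times\R$. For measurable
$X\subset\R^N$, let $X(u)$ be the set of its points of height at most $u$, and
let
$$
\rho_X(u)=nNu^{-N}|X(u)|,\qquad
\|X\|_u^v=\int_u^v\rho_X(t)\,\frac{dt}t,\qquad \|X\|=\|X\|_0^\infty .
$$
Since $|X(u)|$ is increasing,
\begin{equation}
\label{mono}
\rho_X(u)\leq(v/u)^N\rho_X(v)\mbox{ \ for $u\leq v$},\qquad
\rho_X(u)\ll\|X\|_u^{2u}\ll\rho_X(2u).
\end{equation}
If all heights in $X$ are positive, then Fubini's theorem gives
\begin{equation}
\label{fubini}
\|X\|_0^u=\int_X\left(1-(s/u)^N\right)_+ ns^{-N}dx\,ds,\qquad
\|X\|=\int_Xns^{-N}dx\,ds.
\end{equation}
Such an $X$ is an {\it upper set} if $\|X\|<\infty$, and $(x,s)\in X$ implies
$(x,t)\in X$ for $t>s$. Its horizontal sections grow with the height. Hence
\begin{equation}
\label{slices}
\begin{array}{l}
\mbox{the sections up to height $v$ have area at most $|X(2v)|/v$},\\[0.5ex]
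|X(v)\backslash X(u)|\geq\frac{v-u}v\,|X(v)|\mbox{ \ for $0\leq u\leq v$}.
\end{array}
\end{equation}

The upper set of an integrable $f\geq0$ is
$E_f=\{(x,s):\,s>0,\ f(x)>s^{-n}\}$. We have $\|E_f\|=\int f$ and
$\|E_f\Delta E_g\|=\int|f-g|$, and (\ref{BBL}) for $p=-\frac1n$ gives
$$
(1-\lambda)E_f+\lambda E_g\subset E_m.
$$
Let $G$ be the group of maps $\gamma(y)=ay+b$ with ratio $a>0$ and
$b\in\R^n\times\{0\}$. Then $\|\gamma X\|_{au}^{av}=\|X\|_u^v$, and
$\gamma^{-1}E_f$ is the upper set of $a^nf(ax+b)$. Finally, we measure the lack
of convexity by the increasing function
$$
k_X(u)=\min\{|X(u)|,\ |\co X(u)\backslash X(u)|\}.
$$

\begin{lemma}
\label{shrink}
Let $X$ be an upper set, let $0<u_1<u_2\leq\infty$, and let $\rho_X\leq S$ on
$[u_1,\infty)$.
\begin{description}
\item{(i)} If $y$ has height $l\geq0$, then
$\|X+y\|_{u_1}^{u_2}\geq\|X\|_{u_1}^{u_2}-(N+2)Sl/u_1$.
\item{(ii)} If $h$ is a homothety with centre in $\co X(u_1)$ and ratio
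$\kappa\in[\kappa_0,1]$, $\kappa_0>0$, then
$$
\|hX\Delta X\|_{u_1}^{u_2}\leq c(n,\kappa_0)\left((1-\kappa)S+
\int_{u_1}^{u_2/\kappa}\frac{k_X(u)}{u^{N+1}}\,du\right).
$$
\end{description}
\end{lemma}
\proof For (i), let $u_3=\max\{u_1,u_2-l\}$. Then
$$
\|X+y\|_{u_1}^{u_2}\geq\int_{u_1}^{u_3}\rho_X(v)\left(1+\frac lv\right)^{-N-1}
\frac{dv}v\geq\|X\|_{u_1}^{u_3}-\frac{(N+1)Sl}{u_1},
$$
and $\|X\|_{u_3}^{u_2}\leq Sl/u_1$.

For (ii), let $l\in[0,u_1]$ be the height of the centre. For $u\geq u_1$, put
$v=v(u)=l+(u-l)/\kappa\in[u,u/\kappa]$. The set $(hX)(u)=h(X(v))$ lies in
$\co X(v)$ and has volume $\kappa^N|X(v)|$. Thus
$|(hX\backslash X)(u)|\leq k_X(v)$, and
$$
|(hX\Delta X)(u)|\leq2k_X(v)+|X(u)|-\kappa^N|X(v)|.
$$
We multiply by $nNu^{-N-1}$ and integrate over $[u_1,u_2]$. The first term gives
at most a constant times the integral in (ii). As $u=\kappa(v+l')$ for
$l'=l(1-\kappa)/\kappa$, the other two give
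$$
\|X\|_{u_1}^{u_2}-\int_{v(u_1)}^{v(u_2)}\rho_X(v)
\left(1+\frac{l'}v\right)^{-N-1}\frac{dv}v\leq
S\ln\frac1\kappa+\frac{(N+1)Sl'}{u_1}.
$$
This proves (ii). \proofbox

\begin{lemma}
\label{factor}
Let $Q\subset\R^N$ be a convex body, and let $\gamma(y)=ay+b$, $a>0$, satisfy
$|Q\Delta\gamma Q|\leq\eta|Q|$ for $\eta\in[0,\frac1{10}]$. Then $\gamma h'=h$
for some homotheties $h,h'$ with centres in $Q$ and ratios in $[1-5\eta,1]$.
\end{lemma}
\proof We may assume that $\eta>0$ and $0\in Q$. We have
$|a-1|\leq|a^N-1|\leq\eta$, hence $|aQ\Delta Q|\leq\eta|Q|$, and
$|Q\backslash(Q+b)|\leq\eta|Q|$. If $l$ is the length of the longest chord of
$Q$ parallel to $b$, then $|Q\backslash(Q+b)|\geq\min\{1,|b|/l\}|Q|$. Therefore
$b=\eta(y_1-y_2)$ for some $y_1,y_2\in Q$. We take
$$
h'(y)=\left(1-\frac{4\eta}a\right)y+\frac\eta a\,y_2,\qquad
h(y)=(a-4\eta)y+\eta y_1.
$$
Their centres $y_2/4$ and $\eta y_1/(1-a+4\eta)$ lie in $Q$. \proofbox

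We will use the stability of the Brunn-Minkowski inequality from
\cite{FHT1,FHT2}. It is stated there for $(1-\theta)X+\theta Y$ with $|X|=|Y|$,
the constants being controlled by $N$ and $\min\{\theta,1-\theta\}$. Rescaling
gives the following form.

\begin{theo}[Figalli, van Hintum, Tiba]
\label{BM}
For $\Lambda\geq1$ there exist $c,\delta_0>0$, depending on $N$ and $\Lambda$,
as follows. Let $X,Y\subset\R^N$ be Borel sets with
$a=(|X|/|Y|)^{1/N}\in[\Lambda^{-1},\Lambda]$ and
$|X+Y|\leq(1+\delta)(|X|^{1/N}+|Y|^{1/N})^N$, where $\delta\leq\delta_0$. Then
for some $b\in\R^N$,
$$
|\co X\backslash X|+|\co Y\backslash Y|\leq c\,\delta|X|
\mbox{ \ and \ }|X\Delta(aY+b)|\leq c\sqrt\delta\,|X|.
$$
\end{theo}

In particular, if $\theta\approx1-\theta\approx1$ and
$(1-\theta)X(u)+\theta X(u)\subset Y$, then
\begin{equation}
\label{hull}
k_X(u)\ll|Y|-|X(u)|.
\end{equation}
No smallness is needed here, because $k_X(u)\leq|X(u)|$.

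\section{From many scales to one homothety}
\label{secglue}

In this section, the constants in the conclusion depend only on $n$, $\tau_0$
and the constants in the hypotheses.

\begin{prop}
\label{glue}
Let $A,B$ be upper sets with $B(\tau_0)=\emptyset$, $\tau_0>0$, and let
$J\geq3$. For $2\leq k\leq J-1$, let $r_k>0$, $d_k\geq0$, $b_k\in\R^N$, and let
$s_k$ and $t_k$ be non-decreasing sequences. Put $V_k=2^{kN}r_k$ and
$a_k=(|A(s_k)|/|B(t_k)|)^{1/N}$. Assume that whenever the indices are in range,
\begin{description}
\item{(a)} $s_k\approx t_k\approx2^k$, \ $r_{k+1}\approx r_k$, \
$|A(s_k)|\approx|B(t_k)|\approx V_k$, \ and $\rho_B\ll r_k$ on $[t_k,\infty)$;
\item{(b)} $a_k-s_k/t_k\ll d_k$ \ and \ $a_{k+1}-a_k\ll d_k+d_{k+1}$;
\item{(c)} $|\co B(t_k)\backslash B(t_k)|\ll d_k^2V_k$ \ and \
$|A(s_k)\Delta(a_kB(t_k)+b_k)|\ll d_kV_k$.
\end{description}
If $\max d_k$ is below a suitable constant, then there exist $\gamma\in G$ of
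ratio $\approx1$, and $U\approx2^J$, such that
$A(s_2)\cap\gamma B\neq\emptyset$ and
$$
\|\gamma B\backslash A\|_0^U\ll\sum r_kd_k+J\sum r_kd_k^2.
$$
\end{prop}
\proof By (a) and (\ref{slices}), the sections of $B$ at heights $O(2^k)$ have
area $O(2^{-k}V_k)$. Hence shifting a truncation of $B$ at such a height
vertically by $2^k\eta$, or moving its top by $2^k\eta$, changes it by a set of
volume $O(\eta V_k)$.

Let $l_k$ be the height of $b_k$. The two sets in the second estimate of (c)
have their tops at $s_k$ and $a_kt_k+l_k$. By the second line of
(\ref{slices}), these numbers differ by $O(2^kd_k)$. So (b) gives
$l_k\ll2^kd_k$. Removing the vertical component of $b_k$, we obtain
$\gamma_k\in G$ of ratio $a_k$ with
\begin{equation}
\label{local}
|(A\Delta\gamma_kB)(s_k)|\ll d_kV_k.
\end{equation}
We take $\gamma=\gamma_2$. Then $\gamma B$ meets $A(s_2)$. All heights in
$\gamma B$ exceed $a_2\tau_0$, so
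$\|\gamma B\backslash A\|_0^{s_2}\ll r_2d_2$.

Let $L$ be a large integer constant. If $J\leq L+2$, then $U=s_2$ works.
Otherwise let $U=s_{J-L}$. For $2\leq k<J-L$, put $\eta_k=d_k+d_{k+1}$ and
$X_k=\gamma_kB\Delta\gamma_{k+1}B$. We claim that
\begin{equation}
\label{step}
\|X_k\|_{s_k}^U\ll r_k\eta_k+\sum r_jd_j^2.
\end{equation}

By (\ref{local}), $|X_k(s_k)|\ll\eta_kV_k$. By (b), both $a_kt_k$ and
$a_{k+1}t_k$ are within $O(2^k\eta_k)$ of $s_k$. With (c), this shows that
$Q=\co B(t_k)$ satisfies $|\gamma_kQ\Delta\gamma_{k+1}Q|\ll\eta_k|Q|$.
Lemma~\ref{factor} provides homotheties $h,h'$ with centres in $Q$ and ratios
$1-O(\eta_k)\in[\frac12,1]$ such that $\gamma_kh=\gamma_{k+1}h'$. Therefore
$$
X_k\subset\gamma_k(B\Delta hB)\cup\gamma_{k+1}(B\Delta h'B).
$$
Since $k_B$ is increasing, (c) yields
$\int_{t_2}^{t_{J-1}}k_B(u)u^{-N-1}du\ll\sum r_jd_j^2$. We apply
Lemma~\ref{shrink} (ii) to $h$ and $h'$ on $[t_k,t_{J-1}/2]$. If $L$ is large
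enough, then the dilates of this interval by $a_k$ and by $a_{k+1}$ both contain
$[2s_k,4U]$. So the bound in (\ref{step}) holds for $\|X_k\|_{2s_k}^{4U}$. As
$\|X_k\|_{s_k}^{2s_k}\leq2^N\|X_k\|_{2s_k}^{4s_k}$ by (\ref{mono}), the claim
follows.

On $[s_{k-1},s_k]$, $3\leq k\leq J-L$, we use the inclusion
$$
\gamma_2B\backslash A\subset(\gamma_kB\backslash A)\cup X_2\cup\ldots\cup X_{k-1}.
$$
By (\ref{local}), it gives
$\|\gamma B\backslash A\|_0^U\ll\sum r_kd_k+\sum_{k<J-L}\|X_k\|_{s_k}^U$, and
(\ref{step}) completes the proof. \proofbox

\section{The transportation map for the heights}
\label{sectrans}

Let $f,g,m$ be as in Theorem~\ref{main}, with $f$ and $g$ bounded. The infima of
the heights in $(1-\lambda)E_f$ and $\lambda E_g$ have ratio between $\tau^2$
and $\tau^{-2}$. We dilate these two sets and $E_m$ by a common factor, so that
the larger infimum becomes $\frac12$, and translate them horizontally. We obtain
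upper sets $A,B,C$ such that, for $\tau_0=\tau^2/2$ and $e=(0,1)$,
$$
\begin{array}{c}
A+B\subset C,\qquad\|A\|=\|B\|=1,\qquad\|C\|\leq1+\varepsilon,\\[0.5ex]
e\in A\cap B,\qquad A(\tau_0)=B(\tau_0)=\emptyset.
\end{array}
$$

Write $P_X(u)=\|X\|_0^u$. For $\xi\in(0,1)$, define $s=s(\xi)$ and $t=t(\xi)$ by
$$
P_A(s)=P_B(t)=\xi,
$$
and let $z=s+t$, $\theta=t/z$ and $w=\ln(t/s)$. In formulas involving $\xi$, we
abbreviate $\rho_A=\rho_A(s)$ and $\rho_B=\rho_B(t)$. The functions $s,t$ are
$C^1$, tend to infinity as $\xi\to1$, and satisfy $s'/s=1/\rho_A$ and
$t'/t=1/\rho_B$.

Since $A(s)+B(t)\subset C(z)$, the Brunn-Minkowski inequality gives
$$
|C(z)|=(1+\delta)\left(|A(s)|^{1/N}+|B(t)|^{1/N}\right)^N,\qquad
\delta=\delta(\xi)\geq0.
$$
We define $D=D(\xi)$ by
\begin{equation}
\label{Ddef}
1+D=\frac d{d\xi}P_C(z)=(1+\delta)
\left((1-\theta)\rho_A^{1/N}+\theta\rho_B^{1/N}\right)^N
\left(\frac{1-\theta}{\rho_A}+\frac\theta{\rho_B}\right).
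\end{equation}
The mean of order $1/N$ is at least the harmonic mean, so $D\geq\delta\geq0$.
Consequently
\begin{equation}
\label{Dint}
\int_0^1D\leq\varepsilon\mbox{ \ \ and \ \ }\xi\leq P_C(z(\xi))\leq\xi+\varepsilon.
\end{equation}

If $\theta$ is close to $0$ or $1$, then $D$ says little. The next lemma does
not depend on $\theta$. Let
$$
\omega(Z)=\max\{0,\ P_A(Z)-P_C(Z),\ P_B(Z)-P_C(Z)\}.
$$

\begin{lemma}
\label{norise}
There exists $Z_0=Z_0(n)\geq1$ such that if $Z\geq Z_0$, then
$\rho_A,\rho_B,\rho_C\ll\varepsilon+\omega(Z)$ on $[Z,\infty)$.
\end{lemma}
\proof Let $S$ be the supremum of $\rho_A$ and $\rho_B$ on $[Z,\infty)$, which
is finite by (\ref{mono}), and let $u\geq Z\geq1$. As $C$ contains $A+e$ and
$B+e$, Lemma~\ref{shrink} (i) yields
$$
P_C(u)\geq\max\{P_A(u),P_B(u)\}-\omega(Z)-(N+2)S/Z.
$$
If $\xi>\max\{P_A(u),P_B(u)\}$, then $z(\xi)>2u$. Thus (\ref{Dint}) gives
$$
P_C(2u)\leq\max\{P_A(u),P_B(u)\}+\varepsilon.
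$$
Subtracting and using (\ref{mono}), we get
$\rho_C(u)\leq c(n)(\varepsilon+\omega(Z)+S/Z)$. Moreover
$A(u)+e\subset C(2u)$, and similarly for $B$, so
\begin{equation}
\label{ABC}
\rho_A(u),\rho_B(u)\leq2^N\rho_C(2u).
\end{equation}
Hence $S\leq2^Nc(n)(\varepsilon+\omega(Z)+S/Z)$, and the last term is absorbed
if $Z$ is large. \proofbox

Let $Z_k=2^kZ_0$ and $r_k=\rho_C(Z_k)$, so that $\sum r_k\ll1$ by (\ref{mono}).
We call a pair $(\sigma,J)$, where $\sigma>0$ and $J\geq1$ is an integer,
{\it admissible} if
$$
r_k>\sigma\mbox{ \ for $1\leq k<J$, \ \ and \ \ }J\varepsilon\leq c_0\sigma.
$$
Here $c_0=c_0(n,\tau)\in(0,1)$ is a small constant.

\begin{prop}
\label{scales}
Let $(\sigma,J)$ be admissible.
\begin{description}
\item{(i)} If $1\leq k\leq J$, then $\omega(Z_k)\ll r_k+\varepsilon$, and
$\rho_A,\rho_B,\rho_C\ll r_k+\varepsilon$ at all heights $u\gg2^k$.
\item{(ii)} If $J\geq3$, then the hypotheses of Proposition~\ref{glue} hold for
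these $r_k$ and suitable $s_k,t_k,b_k,d_k$. In addition
$$
\sum r_kd_k^2\leq\varepsilon\mbox{ \ \ and \ \ }
|\co A(s_k)\backslash A(s_k)|\ll d_k^2V_k.
$$
\end{description}
\end{prop}
\proof Let $W=1+\ln(Z_2/\tau_0)$. Where $|w|\leq W$, we have
$\theta\approx1-\theta\approx1$, and (\ref{Ddef}) yields
\begin{equation}
\label{ratio}
\min\{1,|\ln(\rho_A/\rho_B)|\}\ll\sqrt D.
\end{equation}
There $w'=\rho_B^{-1}-\rho_A^{-1}\ll\min\{1,\sqrt D\}\,(\ln z)'$, and
$(\ln z)'=(1+D)/\rho_C(z)$. So if $|w|\leq W$ on an interval $I$, then the
Cauchy-Schwarz inequality gives
\begin{equation}
\label{drift}
\left(\int_I|w'|\right)^2\ll\int_I(\ln z)'\cdot\int_I\frac D{\rho_C(z)}.
\end{equation}

Suppose that $J\geq3$. Then $P_C(Z_2)\gg r_1>\varepsilon/c_0$, so
$P_C(Z_2)>\varepsilon$. By (\ref{Dint}), the range of $z$ contains
$[Z_2,\infty)$. If $z=Z_2$, then $s,t\in[\tau_0,Z_2]$, and so $|w|\leq W-1$. On
$[Z_2,Z_J]$ we have $\rho_C\geq2^{-N}\sigma$, so the right hand side of
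(\ref{drift}) is $O(J\varepsilon/\sigma)=O(c_0)$ there. For small $c_0$, we
conclude by continuity that
\begin{equation}
\label{balanced}
|w|\leq W\mbox{ \ whenever \ }Z_2\leq z\leq Z_J.
\end{equation}

For (i), we claim that $\omega(Z_j)\ll r_{j+1}$ if $0\leq j<J$. If $j\leq1$,
then $P_A(Z_j)=\|A\|_{\tau_0}^{Z_j}\ll\rho_A(Z_j)$. If $j\geq2$, then
$Z_j=z(\xi)$ with $s(\xi)\approx Z_j$ by (\ref{balanced}), and (\ref{Dint})
gives
$$
P_A(Z_j)-P_C(Z_j)\leq P_A(Z_j)-P_A(s)\ll\rho_A(Z_j).
$$
The same holds for $B$, and (\ref{ABC}) proves the claim. Now (i) follows from
Lemma~\ref{norise} with $Z=Z_{k-1}$, and from (\ref{mono}).

For (ii), let $I_k=z^{-1}([Z_k,Z_{k+1}])$ and $d_k^2=r_k^{-1}\int_{I_k}D$. Then
$\sum r_kd_k^2\leq\varepsilon$ and $d_k^2\leq\varepsilon/\sigma\leq c_0$. Since
$$
|I_k|=\|C\|_{Z_k}^{Z_{k+1}}-r_kd_k^2\gg r_k,
$$
some $\xi_k\in I_k$ satisfies $D(\xi_k)\ll d_k^2$. Let $s_k=s(\xi_k)$ and
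$t_k=t(\xi_k)$. At $\xi_k$ we have $\delta\ll d_k^2$, and
$\rho_A/\rho_B=1+O(d_k)$ by (\ref{ratio}). Hence
$\rho_A\approx\rho_B\approx\rho_C(z)$. As $\varepsilon<r_k$, (i) and
(\ref{mono}) show that $\rho_C(z)\approx r_k\approx r_{k+1}$. Together with
(\ref{balanced}) and (i), this gives (a). Next,
$$
a_k=\frac{s_k}{t_k}\left(\frac{\rho_A}{\rho_B}\right)^{1/N}
=e^{-w(\xi_k)}(1+O(d_k)),
$$
and $\int_{I_k}|w'|\ll d_k$ by (\ref{drift}), which gives (b).
Theorem~\ref{BM} gives (c) and the estimate for $\co A(s_k)$. The implied
constants do not depend on $c_0$, so $\max d_k$ is as small as required if $c_0$
is. \proofbox

\section{The proof of Theorem~\ref{main}}
\label{secmain}

We may assume that $\varepsilon$ is small. If $\int(f-T)_+$ and $\int(g-T)_+$
are at most $\eta\leq\frac1{10}$, then the functions
\begin{equation}
\label{trim}
f_1=\frac{\min\{f,T\}}{\int\min\{f,T\}},\qquad
g_1=\frac{\min\{g,T\}}{\int\min\{g,T\}},\qquad m_1=\frac m{1-\eta}
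\end{equation}
satisfy (\ref{BBL}), and are within $O(\eta)$ of $f,g,m$ in $L_1$. If $f$ and
$g$ are unbounded, we use this with $\eta=\varepsilon$. So we may assume that
they are bounded, and use the sets $A,B,C$ of Section~\ref{sectrans}.

It is enough to find $\gamma\in G$ of ratio $a\approx1$ with
\begin{equation}
\label{goal}
\|\gamma B\backslash A\|\ll\sqrt\varepsilon.
\end{equation}
Indeed, $\|\gamma B\|=\|A\|$, so $\|\gamma B\Delta A\|\ll\sqrt\varepsilon$,
which is the estimate for $g$. Moreover $\gamma'(y)=y+\gamma^{-1}y$ belongs to
$G$ and maps $A\cap\gamma B$ into $C$. Hence
$\|C\Delta\gamma'A\|\ll\sqrt\varepsilon$, which is the estimate for $m$.

Let $\sigma=c_1\sqrt\varepsilon$, and let $J\geq1$ be the first index with
$r_J\leq\sigma$. As $(J-1)\sigma\leq\sum r_k\ll1$, the pair $(\sigma,J)$ is
admissible if $c_1=c_1(n,\tau)$ is large.

\medskip
\noindent{\bf Low heights. } If $J\geq3$, we take $\gamma$ and $U$ from
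Proposition~\ref{glue}. Here $\sum r_kd_k\ll\sqrt\varepsilon$ by the
Cauchy-Schwarz inequality, and $J\sum r_kd_k^2\leq J\varepsilon\leq\sigma$. If
$J\leq2$, we take the identity and $U=\tau_0$. In both cases $U\approx2^J$,
$$
\|\gamma B\backslash A\|_0^U\ll\sqrt\varepsilon,
$$
and there are points $y_B\in B$ and $y_A=\gamma y_B\in A$ of height $O(1)$.

Let $y_0=y_A+y_B$. Choose $Z\approx2^J$ that is at least $U$, $Z_J$ and the
height of $y_0$. Proposition~\ref{scales} (i) with $k=J$ shows that
$\|\gamma B\|_U^Z\ll\sqrt\varepsilon$, and that
\begin{equation}
\label{flat}
\omega(Z)\ll\sqrt\varepsilon,\qquad
\rho_A,\rho_B,\rho_C\ll\sqrt\varepsilon\mbox{ \ on $[Z,\infty)$}.
\end{equation}

\medskip
\noindent{\bf Large heights. } The upper sets $A'=A+y_B$ and $B'=B+y_A$ lie in
$C$. By Lemma~\ref{shrink} (i) and (\ref{flat}),
$$
\|A'\|_Z^\infty\geq1-P_A(Z)-O(\sqrt\varepsilon)\geq\|C\|_Z^\infty-O(\sqrt\varepsilon),
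$$
and similarly for $B'$. Therefore $E=A'\cap B'$, which contains $y_0$, satisfies
\begin{equation}
\label{CE}
\|C\backslash E\|_Z^\infty\ll\sqrt\varepsilon.
\end{equation}
Now $E+E\subset C+y_0$, so $E(u)+E(u)\subset C(2u)+y_0$. By (\ref{hull}),
$k_E(u)\ll2^{-N}|C(2u)|-|E(u)|$. Thus
$$
\int_Z^\infty\frac{k_E(u)}{u^{N+1}}\,du\ll\|C\|_{2Z}^\infty-\|E\|_Z^\infty
\ll\sqrt\varepsilon.
$$

We note that if $\psi(y)=a'y+b'$, where $a'\approx1$ and $b'$ has height $O(1)$,
then $|(\psi X)(u)|\ll|X(\Lambda u)|$ for $u\geq1$ and some constant
$\Lambda\geq1$. Hence
\begin{equation}
\label{quasi}
\|\psi X\|_Z^\infty\ll\|X\|_Z^\infty\mbox{ \ for any measurable $X\subset\R^N$}.
\end{equation}
Let $h$ be the homothety with centre $y_0$ and ratio $a$. We apply
Lemma~\ref{shrink} (ii) to $E$ and $h$ if $a\leq1$. If $a>1$, we apply it to
$h^{-1}$ and use (\ref{quasi}). In both cases
$\|hE\Delta E\|_Z^\infty\ll\sqrt\varepsilon$. Finally $\gamma B+y_B=hB'$, and so
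$$
(\gamma B\backslash A)+y_B=hB'\backslash A'\subset
h(C\backslash E)\cup(hE\backslash E).
$$
By (\ref{CE}) and (\ref{quasi}),
$\|\gamma B\backslash A\|_Z^\infty\ll\sqrt\varepsilon$. This proves
(\ref{goal}). \proofbox

\section{The proofs of Theorem~\ref{concave} and Corollary~\ref{rate}}

\noindent{\it Proof of Theorem~\ref{concave}: } We use the linear estimate of
\cite{FHT3}: if $p>-\frac1n$, and the integrable $f_0,m_0\geq0$ satisfy
$m_0(\frac{x+y}2)\geq M_p(f_0(x),f_0(y))$ with $\lambda=\frac12$, then some
$p$-concave $h_0$ satisfies
\begin{equation}
\label{linear}
\int|f_0-h_0|\leq c(n,p)\int(m_0-f_0).
\end{equation}

Here constants may depend also on $\alpha,\beta,\Gamma$, and $\varepsilon$ is
small. The hypothesis gives $\int_As^{n\beta}\,ns^{-N}\leq\Gamma/(1-\beta)$, and
hence $\rho_A(u)\ll u^{-n\beta}$. Let $\sigma=\varepsilon^{(1+\alpha)/2}$, and
let $J$ be maximal such that $(\sigma,J)$ is admissible. If $J\geq3$, then
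$\sigma<r_{J-1}\approx\rho_A(s_{J-1})$. So in any case
\begin{equation}
\label{fewscales}
2^J\ll\sigma^{-1/(n\beta)}.
\end{equation}
In particular $(J+1)\varepsilon\leq c_0\sigma$, and the maximality of $J$ forces
$r_J\leq\sigma$. By Proposition~\ref{scales} (i),
$\rho_A(u)\ll\min\{\sigma,u^{-n\beta}\}$ for $u\gg2^J$. Therefore
\begin{equation}
\label{tailmass}
\|A\|_u^\infty\ll\sigma|\ln\sigma|\mbox{ \ for $u\gg2^J$}.
\end{equation}
Since $\|A\|_{\tau_0}^\infty=1$, this implies $J\geq3$.

Let $v=s_{J-1}/2$, let $\Omega\subset\R^n$ be the section of $A$ at height $v$,
and let
$$
A_0=A\cap(\Omega\times\R),\qquad C_0=\mbox{$\frac12$}(A_0+A_0).
$$
Then $A_0(v)=A(v)$, and $\|A\backslash A_0\|\ll\sigma|\ln\sigma|$ by
(\ref{tailmass}). For $u\leq v$ we have
$(C_0\backslash A_0)(u)\subset\co A(2u)\backslash A(2u)$. So
Proposition~\ref{scales} (ii) gives
$\|C_0\backslash A_0\|_0^v\ll\sum r_kd_k^2\leq\varepsilon$. Moreover
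$v|\co\Omega|\leq|\co A(2v)|\ll\sigma v^N$, because $r_{J-1}\leq2^Nr_J$. Thus
$\|C_0\|_v^\infty\ll\sigma$, and $\|C_0\backslash A_0\|\ll\sigma$.

The sets $A_0$ and $C_0$ are the strict epigraphs of functions
$F\geq H\geq\tau_0$, where the finite values of $F$ are less than $v$. For a
small constant $\eta>0$, we obtain $\int(H^{-n-\eta}-F^{-n-\eta})\ll\sigma$. By
(\ref{linear}) with $p=-1/(n+\eta)$, some convex $\Psi:\R^n\to(0,\infty]$
satisfies $\int|F^{-n-\eta}-\Psi^{-n-\eta}|\ll\sigma$. We replace the values of
$\Psi$ above $2v$ by infinity. This keeps $\Psi$ convex, and at most doubles the
integrand. Now
$$
\int|F^{-n}-\Psi^{-n}|\leq(2v)^\eta\int|F^{-n-\eta}-\Psi^{-n-\eta}|
\ll\sigma^{1-\eta/(n\beta)}
$$
by (\ref{fewscales}). For small $\eta$, it follows that $A$ is within
$O(\varepsilon^\alpha)$ of the epigraph of $\Psi$. Since $E_f$ is the image of
$A$ under an element of $G$, we are done. \proofbox

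\noindent{\it Proof of Corollary~\ref{rate}: } Decreasing $p$ if necessary, we
may assume that $\nu=-np\in[\frac12,1)$. We may also assume that
$\eta=\varepsilon/(1-\nu)$ is small.

First we compare the heights. For $\xi\in(0,1)$, define $u,v$ by
$\|E_f(u)\|=\|E_g(v)\|=\xi$, and let $x=|\{f>u^{-n}\}|$ and
$y=|\{g>v^{-n}\}|$. The functions $u,v$ are locally Lipschitz, with
$u'=u^N/(nx)$ and $v'=v^N/(ny)$ almost everywhere. For $\psi=M_\nu(u,v)$, the
Brunn-Minkowski inequality gives $|\{m>\psi^{-n}\}|\geq M_{1/n}(x,y)$. With
$\tilde\nu=(n+\nu)/N$, H\"older's inequality yields
\begin{eqnarray*}
\int m&\geq&\int_0^1nM_{1/n}(x,y)\,\psi^{-N}\psi'\,d\xi\\
&=&\int_0^1\frac{M_{1/n}(x,y)}{\psi^{n+\nu}}
\left(\frac{(1-\lambda)u^{n+\nu}}x+\frac{\lambda v^{n+\nu}}y\right)d\xi\\
&\geq&\int_0^1\left(\frac{M_{\tilde\nu}(u,v)}{M_\nu(u,v)}\right)^{n+\nu}d\xi.
\end{eqnarray*}
Now $q^2\frac d{dq}\ln M_q(u,v)$ is the relative entropy, with respect to
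$(1-\lambda,\lambda)$, of the probability vector proportional to
$((1-\lambda)u^q,\lambda v^q)$. For $q\in[\frac12,1]$ it is
$\gg\min\{1,\ln^2(u/v)\}$. As $\tilde\nu-\nu\approx1-\nu$, we deduce that
\begin{equation}
\label{heights}
\int_0^1\min\{1,\ln^2(u/v)\}\,d\xi\ll\eta.
\end{equation}
The function $(1-(s/t)^N)_+$ is bounded and Lipschitz in $\ln s$, so
(\ref{fubini}) implies
\begin{equation}
\label{cdf}
\|E_f\|_0^t-\|E_g\|_0^t\ll\sqrt\eta\mbox{ \ for all $t>0$}.
\end{equation}

Let $T=2\min\{\sup f,\sup g\}$ if this is finite, and let $T$ be very large
otherwise. By (\ref{heights}), $\int(f-T)_+$ and $\int(g-T)_+$ are $O(\eta)$.
The functions $f_1,g_1$ in (\ref{trim}) have comparable suprema. So
Theorem~\ref{main} provides $\gamma\in G$ of ratio $a\approx1$ such that
$E=E_{f_1}\cap\gamma E_{g_1}$ is within $O(\sqrt\eta)$ of $E_f$ and of
$\gamma E_g$.

It remains to remove the dilation. We have
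$(1-\lambda)E+\lambda\gamma^{-1}E\subset E_{m_1}$. Hence
$(1-\theta)E+\theta E\subset C'$, where $\theta\approx1-\theta\approx1$ and $C'$
is an image of $E_{m_1}$ under $G$. By (\ref{hull}),
$$
\int_0^\infty k_E(t)t^{-N-1}dt\ll\|C'\|-\|E\|\ll\sqrt\eta.
$$
Let $\kappa=\min\{a,1/a\}$. By (\ref{cdf}), $\|E\|_t^{t/\kappa}\ll\sqrt\eta$ for
all $t$, and hence $(1-\kappa)\sup\rho_E\ll\sqrt\eta$.

Choose a point of $E$ whose height $u_1$ satisfies $E(u_1/2)=\emptyset$, and let
$h$ be the homothety with this centre and ratio $\kappa$.
Lemma~\ref{shrink} (ii) and (\ref{mono}) give $\|hE\Delta E\|\ll\sqrt\eta$. The
map $h$ is some $\gamma'\in G$ of ratio $\kappa$ followed by an upward
translation. Thus $hE\subset\gamma'E$, and
$\|\gamma'E\Delta E\|=2\|E\backslash\gamma'E\|\ll\sqrt\eta$. Either
$\gamma'\gamma$ or $(\gamma')^{-1}\gamma$ is a horizontal translation, and it
moves $E_g$ to within $O(\sqrt\eta)$ of $E_f$. \proofbox

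\section{The proof of Theorem~\ref{sobolev}}

Instead of Theorem~\ref{BM}, we use the theorem of A. Figalli, F. Maggi,
A. Pratelli \cite{FMP10}. Let $Q\subset\R^N$ be a convex body with support
function $h_Q$, and let $X$ be a bounded set of positive volume and finite
perimeter, with outer normal $\nu_X$. Then
\begin{equation}
\label{wulff}
\int_{\partial X}h_Q(\nu_X)=N|X|^{n/N}|Q|^{1/N}(1+\delta),\qquad\delta\geq0,
\end{equation}
and $|X\Delta(aQ+b)|\leq c(N)\sqrt\delta\,|X|$ for $a=(|X|/|Q|)^{1/N}$ and some
$b$.

In this section, constants depend only on $n$ and $p$. Passing to $|\varphi|$
and approximating, we may assume that $\varphi\geq0$ is smooth with compact
support, and that $\varepsilon>0$ is small. Let $\Psi(x)=1+|x|_K^{p'}/p'$, whose
Legendre transform is $\Psi^*=h_K^p/p-1$. We rescale $K$ so that
$\int\Psi^{-n}=1$. Let $F=\varphi^{-p^*/n}$, and let $A$ and $B$ be the upper
sets of $F^{-n}=\varphi^{p^*}$ and $\Psi^{-n}$. Then $S_K$ and $\rho_B$ depend
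only on $n$ and $p$, and
$$
\rho_B(t)\approx t^{-n/p}\mbox{ \ for $t\geq2$}.
$$
Define $s,t,w$ as in Section~\ref{sectrans}, and put $q=\rho_B/\rho_A$. As
$p<n$, we have $\int_0^1t\,d\xi<\infty$.

By Sard's theorem, $A(s)$ is a Lipschitz domain up to a null set for almost all
$\xi$. Its boundary consists of a part of the graph of $F$ and a horizontal top.
Since $h_{B(t)}(y,-1)\leq\Psi^*(y)$, formula (\ref{wulff}) for $A(s)$ and $B(t)$
gives
$$
\int_{\{F<s\}}\Psi^*(\nabla F)\geq
N|A(s)|^{n/N}|B(t)|^{1/N}(1+\delta)-t\,|\{F<s\}|.
$$
We multiply by $nNs^{-N}$ and integrate in $s$. Here
$nNs^{-N}|\{F<s\}|\,ds=d\rho_A+N\,d\xi$. Moreover
$-\int t\,d\rho_A=\int\rho_A\,dt=\int tq^{-1}d\xi$. The boundary terms vanish
because $\rho_A\to0$ as $\xi\to0$, and $\rho_A\leq N(1-\xi)$. We obtain
\begin{equation}
\label{sobtrans}
\frac Np\left(\frac{p^*}n\right)^p\int h_K(\nabla\varphi)^p-N
=N\int\Psi^*(\nabla F)F^{-n}\geq\int_0^1t\,(1+D)\,d\xi,
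\end{equation}
where now
$$
D=Nq^{1/N}(1+\delta)+q^{-1}-N-1\gg\min\{1,\ln^2q\}+q^{1/N}\delta.
$$
For $F=\Psi$, equality holds in (\ref{sobtrans}) with $D=0$. Since $t\geq1$,
subtraction yields $\int_0^1D\ll\varepsilon$.

Let $r_k=2^{-kn/p}$ and $I_k=t^{-1}([2^k,2^{k+1}])$ for $k\geq1$. Then
$|I_k|\approx r_k$, and $\rho_B\approx r_k$ on $I_k$. Let $J$ be the first index
with $r_J\leq\sqrt\varepsilon$, so $3\leq J\ll|\ln\varepsilon|$. For
$2\leq k<J$, put $d_k^2=r_k^{-1}\int_{I_k}D\ll\sqrt\varepsilon$.

We claim that $q\ll1$ on these $I_k$. The function $\rho_A+N\xi=N\|A(s)\|$ is
increasing. If $\rho_A\leq c_2r_k$ at some $\xi\in I_k$, for a small constant
$c_2$, then $q\geq2$ on $[\xi-c_2r_k,\xi]\subset I_{k-1}\cup I_k$. This would
give $\int D\gg r_k>\sqrt\varepsilon$, which is false for small $\varepsilon$.

It follows that $w'=(1-q)/\rho_B\ll\sqrt D/r_k$ on $I_k$, and
$\int_{I_k}|w'|\ll d_k$. Choose $\xi_k\in I_k$, outside the exceptional null
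set, with $D(\xi_k)\ll d_k^2$. Let $s_k=s(\xi_k)$ and $t_k=t(\xi_k)$. After
dilating $A$, which does not change $q$ or $\delta$, we have $s_2=t_2$. Since
$\sum d_k\ll J\varepsilon^{1/4}\ll1$, we get $s_k\approx t_k\approx2^k$. At
$\xi_k$ we have $q=1+O(d_k)$ and $\delta\ll d_k^2$, and $B$ is convex. Thus (a),
(b) and (c) of Proposition~\ref{glue} hold, and some $\gamma\in G$ satisfies
$$
\|\gamma B\backslash A\|\leq\|\gamma B\backslash A\|_0^U+\|\gamma B\|_U^\infty
\ll\sqrt\varepsilon+J\varepsilon+r_J\ll\sqrt\varepsilon.
$$
As $\gamma B$ is the upper set of an element of ${\cal M}_K$, and
$\|\gamma B\|=\|A\|$, the theorem follows. \proofbox

\section{Appendix - Examples}

In all examples $p=-\frac1n$ and $\lambda=\frac12$. The three functions are to
be divided by $\int f=\int g$.

\begin{example}
\label{exfail}
For large $T$, let $\Phi(t)=\min\{1+2t,\,1+\sqrt T+t\}$. For $|x|\leq T$, put
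$$
f(x)=g(x)=\Phi(|x|)^{-n},\qquad m(x)=2^n\Phi(2|x|)^{-n},
$$
and let the functions vanish elsewhere. As $\Phi$ is increasing and subadditive,
the pointwise condition in (\ref{BBL}) holds. We have $\int f\approx\ln T$ and
$$
\int m-\int f=\int_{T<|x|\leq2T}\Phi(|x|)^{-n}dx\ll1,
$$
so $\varepsilon\ll1/\ln T$.

Let $h=\Psi^{-n}$ with $\Psi$ positive and convex, and restrict $\Psi$ to a ray
from the origin. Let $t_1\in[T^{0.1},T^{0.2}]$, $t_2\in[T^{0.3},T^{0.4}]$ and
$t_3\in[T^{0.6},T^{0.7}]$. Convexity gives
$\Psi(t_2)\leq\Psi(t_1)+\frac{t_2}{t_3}\Psi(t_3)$. So the inequalities
$$
\Psi(t_1)\leq3t_1,\qquad\Psi(t_2)\geq1.8\,t_2,\qquad\Psi(t_3)\leq1.2\,t_3
$$
are incompatible, and one of them fails on its whole interval. On the three
intervals, $\Phi(t)/t$ is close to $2$, $2$ and $1$. Integration in polar
coordinates yields $\int|f-h|\gg\ln T\approx\int f$.
\end{example}

\begin{example}
\label{exsharp}
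Let $h(x)=(1+\max\{x_1,0\})^{-n}$ and $\phi(v)=\int_0^v(1+t)^{-n}dt$. For small
$\eta>0$, let $f$ and $g$ be the restrictions of $h$ to
$[\phi(v)-2,v]\times[0,1]^{n-1}$ for $v=1+\eta$ and $v=1-\eta$. Let $m$ be the
restriction of $h$ to the average of the two boxes. Then $\int f=\int g=2$ and
$$
\int m-2=\phi(1)-\mbox{$\frac12$}(\phi(1+\eta)+\phi(1-\eta))\approx\eta^2.
$$
Suppose that $d=\int|f(x)-a^ng(ax+b)|\,dx$ is small. The constant parts of $f$
and $g$ show that $a-1\ll d$, and then the decreasing parts show that
$b_1\ll d$. The right ends of the supports now give
$d\gg\eta\approx\sqrt\varepsilon$.
\end{example}

\begin{example}
\label{exsup}
Let $Q=[0,1]^n$, and let $X$ be a union of two disjoint closed cubes with
$|X|=1$. Let
$$
f=1_Q,\qquad g=\eta^{-n}1_{\eta X},\qquad m=2^n(1+\eta)^{-n}1_{(Q+\eta X)/2}.
$$
Then (\ref{BBL}) holds, and $\int m\to1$ as $\eta\to0$. The distance of $f$ from
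the functions $a^ng(ax+b)$ is positive and independent of $\eta$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BB10} K.M. Ball, K.J. B\"or\"oczky: Stability of the
Pr\'ekopa-Leindler inequality. Mathematika 56 (2010).

\bibitem{BB11} K.M. Ball, K.J. B\"or\"oczky: Stability of some versions of the
Pr\'ekopa-Leindler inequality. Monatsh. Math. 163 (2011).

\bibitem{BE91} G. Bianchi, H. Egnell: A note on the Sobolev inequality.
J. Funct. Anal. 100 (1991).

\bibitem{BL08} S.G. Bobkov, M. Ledoux: From Brunn-Minkowski to sharp Sobolev
inequalities. Ann. Mat. Pura Appl. 187 (2008).

\bibitem{BCFGG} F. Bolley, D. Cordero-Erausquin, Y. Fujita, I. Gentil,
A. Guillin: New sharp Gagliardo-Nirenberg-Sobolev inequalities and an improved
Borell-Brascamp-Lieb inequality. Int. Math. Res. Not. (2020).

\bibitem{Bor75} C. Borell: Convex set functions in $d$-space. Period. Math.
Hungar. 6 (1975).

\bibitem{BD21} K.J. B\"or\"oczky, A. De: Stability of the Pr\'ekopa-Leindler
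inequality for log-concave functions. Adv. Math. 386 (2021).

\bibitem{BFR24} K.J. B\"or\"oczky, A. Figalli, J.P.G. Ramos: A quantitative
stability result for the Pr\'ekopa-Leindler inequality for arbitrary measurable
functions. Ann. Inst. H. Poincar\'e C 41 (2024).

\bibitem{BrL76} H.J. Brascamp, E.H. Lieb: On extensions of the Brunn-Minkowski
and Pr\'ekopa-Leindler theorems, including inequalities for log concave
functions, and with an application to the diffusion equation. J. Funct. Anal. 22
(1976).

\bibitem{CFMP} A. Cianchi, N. Fusco, F. Maggi, A. Pratelli: The sharp Sobolev
inequality in quantitative form. J. Eur. Math. Soc. 11 (2009).

\bibitem{CNV04} D. Cordero-Erausquin, B. Nazaret, C. Villani: A
mass-transportation approach to sharp Sobolev and Gagliardo-Nirenberg
inequalities. Adv. Math. 182 (2004).

\bibitem{Dub77} S. Dubuc: Crit\`eres de convexit\'e et in\'egalit\'es
int\'egrales. Ann. Inst. Fourier 27 (1977).

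\bibitem{FHT1} A. Figalli, P. van Hintum, M. Tiba: Sharp quantitative stability
of the Brunn-Minkowski inequality. arXiv:2310.20643.

\bibitem{FHT2} A. Figalli, P. van Hintum, M. Tiba: Sharp stability of the
Brunn-Minkowski inequality via optimal mass transportation. arXiv:2407.10932.

\bibitem{FHT3} A. Figalli, P. van Hintum, M. Tiba: Sharp quantitative stability
for the Pr\'ekopa-Leindler and Borell-Brascamp-Lieb inequalities.
arXiv:2501.04656.

\bibitem{FMP10} A. Figalli, F. Maggi, A. Pratelli: A mass transportation
approach to quantitative isoperimetric inequalities. Invent. Math. 182 (2010).

\bibitem{FMP13} A. Figalli, F. Maggi, A. Pratelli: Sharp stability theorems for
the anisotropic Sobolev and log-Sobolev inequalities on functions of bounded
variation. Adv. Math. 242 (2013).

\bibitem{FR24} A. Figalli, J.P.G. Ramos: Improved stability versions of the
Pr\'ekopa-Leindler inequality. Preprint (2024).

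\bibitem{FZ22} A. Figalli, Y.R.-Y. Zhang: Sharp gradient stability for the
Sobolev inequality. Duke Math. J. 171 (2022).

\bibitem{GS17} D. Ghilli, P. Salani: Quantitative Borell-Brascamp-Lieb
inequalities for power concave functions. J. Convex Anal. 24 (2017).

\bibitem{MR26} J.M. Machado, J.P.G. Ramos: A height transportation approach to
the quantitative Pr\'ekopa-Leindler inequality. arXiv:2611.03295.

\bibitem{RS17} A. Rossi, P. Salani: Stability for Borell-Brascamp-Lieb
inequalities. In: Geometric Aspects of Functional Analysis, Lecture Notes in
Math. 2169, Springer, 2017.

\end{thebibliography}

\end{document}
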